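# Balanced excited random walks are Brownian in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a strong law for the range and an invariance principle for the balanced excited random walks of Benjamini, Kozma and Schapira in every dimension $d\ge3$. The same holds for every elliptic zero-drift walk with bounded steps whose step law depends on its earlier departures from the current site. All these walks are transient, with escape rate $n^{1/2+o(1)}$. The interaction need not be weak.

## 1. Introduction

### Previous results

The balanced excited random walk $M(d,d_1,d_2)$ on $\mathbb Z^d$, where $d_1+d_2\ge d$, was introduced in [BKS] and extended in [CPR]. On its first departure from a site, it takes a simple random walk step in the first $d_1$ coordinates. On later departures it uses the last $d_2$ coordinates.

- Transience was proved for $M(4,2,2)$ by Benjamini, Kozma and Schapira [BKS], and for $M(3,1,2)$ by Peres, Schapira and Sousi [PSS]. Camarena, Panizo and Ramírez [CPR] treated most cases with $d\ge4$.
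- Peres and Qin [PQ] recently proved transience of $M(3,2,1)$. They bound its range below by $cn/((\log n)^{3/2}(\log\log n)^3)$, and note the bound $cn/\log n$ for $M(3,1,2)$.
- Qin [Q] proved transience in the remaining cases with $d\ge3$, with escape rate $n^{1/2+o(1)}$ for three of them.

These works give neither a law of large numbers for the range nor a scaling limit. The cut-time method of [BSZ] is unavailable in dimensions three and four, because it needs a random walk projection of dimension at least five.

For walks with more general local memory, Chan, Greco, Levine and Li [CGLL] proved an invariance principle in two situations: when all local covariances coincide, and when the initial environment is ergodic and "native", meaning stationary as seen from the walker. They wrote that a higher-dimensional scaling limit in a non-native environment was expected to "require major new ideas".

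Zero drift and ellipticity alone do not suffice, since such walks can be recurrent in any dimension [GMMW, PPS].

### New results

Fix a finite set $S\subset\mathbb Z^d$. A *rule* assigns to each finite word $w$ over $S$ a mean-zero probability measure $q(\cdot\mid w)$ on $S$. A *configuration* $\eta$ assigns a finite word to each site.

At time $t$ the walker is at $X_t$ and reads the word $w_t=\eta_t(X_t)$. It samples $\Delta_t$ from $q(\cdot\mid w_t)$, appends $\Delta_t$ to that word, and moves to $X_{t+1}=X_t+\Delta_t$. Write $\mathbb P_{x,\eta}$ for the law started from $(x,\eta)$, and $\mathbb P$ for the law started at $0$ with all words empty.

Call $t$ *fresh* if $w_t$ is empty, and put
$$\mathcal R_n=\{X_t:0\le t<n,\ t\text{ fresh}\}.$$
Under $\mathbb P$, this is the range. We consider two classes of rules.

**(T) Two laws.** The rule uses $\mu_1$ on the empty word and $\mu_2$ on all other words. Neither law is $\delta_0$, and their covariance matrices satisfy $\Sigma_1+\Sigma_2>0$. Both matrices may be singular.

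**(U) Elliptic rules.** There are $m,\kappa>0$ such that, under every $\mathbb P_{x,\eta}$, the covariance of $X_m-X_0$ is at least $\kappa I$.

Class (T) contains every $M(d,d_1,d_2)$. Class (U) contains all uniformly elliptic balanced cookie walks with the same finite or infinite stack of cookies at each site.

**Theorem 1.** *Let $d\ge3$ and assume (T) or (U). There are a deterministic $p\in(0,1)$ and a deterministic positive definite matrix $\Sigma$ such that, under $\mathbb P$:*

*(a) Almost surely, $|\mathcal R_n|/n\to p$ and $n^{-1}\sum_{t<n}\Delta_t\Delta_t^\top\to\Sigma$. In case (T), $\Sigma=p\Sigma_1+(1-p)\Sigma_2$.*

*(b) The process $(X_{\lfloor nu\rfloor}/\sqrt n)_{u\ge0}$ converges weakly to Brownian motion with covariance $\Sigma$.*

*(c) Almost surely, $|X_n|=n^{1/2+o(1)}$.*

**Corollary 2.** *Let $d\ge3$. Let $\mathcal Q$ be a family of rules such that (U) holds, with fixed $m$ and $\kappa$, whichever member of $\mathcal Q$ is used at each site. Give the sites i.i.d. rules from $\mathcal Q$. Then (a)–(c) hold in almost every environment, with nonrandom $p$ and $\Sigma$.*

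Corollary 2 gives quenched scaling limits for the elliptic martingale walks of [CGLL] on $\mathbb Z^d$, $d\ge3$, with any i.i.d. initial labels, including constant ones.

We obtain no formula for $p$ and no rate of convergence, and we make no claim for $d=2$.

### Method

Parts of our argument resemble that of Georgiou, Mijatović and Wade [GMW]. They show that the region where the covariance of a zero-drift walk is uncontrolled is *null*, meaning that it is occupied for a vanishing fraction of the time. The compensators of the non-Markovian squared radius then converge as time averages, and the radius converges to a Bessel process.

In Section 3 we prove nullity for a region that is random and grows with time: the neighbourhood of the walk's own distant past. In Section 6 we obtain their Bessel limit uniformly over a class of pasts, which gives transience.

The limiting compensator is prescribed in [GMW] and unknown here. In Section 4 we show that it is unique. At a local point of increase, the walk forgets its past. Such a point occurs at scale $2^k$ with probability at least of order $1/k$. Since $\sum 1/k=\infty$, every stationary regime contains macroscopic pieces drawn from one common family of paths. This forces all stationary regimes to have the same averages.

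## 2. Preliminaries

Constants $c,C$ may depend on the rule, but not on $(x,\eta)$. Let $(\mathcal F_t)$ be the natural filtration and $L=\max_{y\in S}|y|$. Besides standard martingale inequalities and ergodic theory, we use two standard facts.

**Martingale invariance principle** [EK, Theorem 7.1.4]. Consider a sequence of martingales with increments in $S$, and let $a_j\to\infty$. Suppose $a_j^{-1}\sum_{t<ua_j}\Delta_t\Delta_t^\top\to u\Sigma$ in probability for every $u>0$. Then $(X_{\lfloor ua_j\rfloor}-X_0)/\sqrt{a_j}$ converges weakly to Brownian motion with covariance $\Sigma$.

**Heat kernel bound.** If a centred, finitely supported lattice law $\mu$ has support spanning a space of dimension $v$, then
$$\mu^{*n}(y)\le Cn^{-v/2}\exp(-c|y|^2/n).\tag{1}$$

Both classes of rules have the following properties, for suitable $m$, $\kappa$ and $e\in\mathbb Z^d\setminus\{0\}$.

- **(P1)** At fresh times, $\operatorname{Cov}(X_{t+m}-X_t\mid\mathcal F_t)\ge\kappa I$.
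- **(P2)** The height $H_t=e\cdot X_t$ always satisfies $\operatorname{Var}(H_{t+m}-H_t\mid\mathcal F_t)\ge\kappa$.

Under (U), both are immediate. Under (T), choose $e$ outside the kernels of $\Sigma_1$ and $\Sigma_2$ to get (P2).

For (P1), note that $0$ is a rational convex combination of the support of $q(\cdot\mid\varnothing)$. So some nonempty sequence of steps in that support sums to zero. Follow this sequence for as long as the times remain fresh. This shows, for any rule:

- **(P3)** After a fresh time, a non-fresh time occurs within a bounded number of steps with probability at least $c$.

Under (T), the covariance in (P1) is therefore at least $\Sigma_1+c\Sigma_2$ when $m$ is large.

The height is an integer-valued martingale with jumps bounded by some integer $b$. Let $\tau$ be a stopping time for which $H_{t\wedge\tau}-H_0$ is bounded. Under any $\mathbb P_{x,\eta}$,
$$\mathbb E\tau\le C\bigl(1+\mathbb E(H_\tau-H_0)^2\bigr),\qquad \mathbb E\max_{t\le\tau}|X_t-X_0|^2\le C\,\mathbb E\tau.\tag{2}$$
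The second bound is Doob's inequality. For the first, we may truncate $\tau$, and (P2) gives
$$\kappa\,\mathbb E\tau\le\mathbb E\sum_{t<\tau}\sum_{i<m}(e\cdot\Delta_{t+i})^2\le m\bigl(\mathbb E(H_\tau-H_0)^2+mb^2\bigr).$$
Optional stopping now gives, for integers $h\ge1$,
$$\frac1{h+b}\le\mathbb P_{x,\eta}\bigl(H-H_0\text{ enters }[h,\infty)\text{ before becoming negative}\bigr)\le\frac b{h+b}.\tag{3}$$

## 3. The distant past is null

### 3.1 An occupation bound

The first lemma is a form of the Aleksandrov–Krylov estimate [K]. Lawler [L] used estimates of this kind for balanced random environments.

**Lemma 3.** *For every finite $A\subset\mathbb Z^d$,*
$$\mathbb E_{x,\eta}\#\{t<T:t\text{ fresh},\ X_t\in A\}\le CT^{1/2}|A|^{1/d}.$$
*Under (U), the word "fresh" may be omitted.*

*Proof.* We use the standard semi-discrete transport construction. Assume $A\neq\varnothing$, and let $Q$ be the closed ball about $0$ of volume $|A|$. For $h\in\mathbb R^A$, put
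$$v_h(z)=\max_{a\in A}(z\cdot a-h_a),\qquad \Phi(h)=\sum_ah_a+\int_Qv_h(z)\,dz.$$
The function $\Phi$ is continuous, unchanged by adding a constant to $h$, and coercive on $\{\min h=0\}$. So it has a minimizer $h$. Ties in the maximum have measure zero, and differentiating in $h_a$ shows that
$$Q_a=\{z\in Q:v_h(z)=z\cdot a-h_a\}$$
has volume one. Hence $Q_a$ contains points $z,z'$ with $|z-z'|\ge1$.

The function $\varphi(y)=\max_{z\in Q}(z\cdot y-v_h(z))$ is convex and $C|A|^{1/d}$-Lipschitz. Since $\varphi(a)\le h_a$,
$$\varphi(a+y)-\varphi(a)\ge\max(z\cdot y,z'\cdot y)=\tfrac12(z+z')\cdot y+\tfrac12|(z-z')\cdot y|.$$

By convexity, $\mathbb E[\varphi(X_{t+m})-\varphi(X_t)\mid\mathcal F_t]\ge0$ at all times. If $t$ is fresh and $X_t\in A$, then (P1) and the last display bound it below by $\kappa/(2mL)$. Under (U), freshness is not needed. Finally,
$$\sum_{t<T}\mathbb E[\varphi(X_{t+m})-\varphi(X_t)]=\sum_{i<m}\mathbb E[\varphi(X_{T+i})-\varphi(X_i)]\le C|A|^{1/d}\sqrt T.\qquad\square$$

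For integers $s\ge1$ and $D\ge s^2$, define
$$N(s,D)=\{t\text{ fresh}:|X_t-X_u|\le s\text{ for some }u\ge0\text{ with }D<t-u\le2D\}.$$
For $a\ge0$ and $a'=\max(a-2D,0)$, we claim that
$$\mathbb E_{x,\eta}\bigl[|N(s,D)\cap[a,a+D)|\ \big|\ \mathcal F_{a'}\bigr]\le CD(s^2/D)^{1/6}.\tag{4}$$

Every time counted here is a fresh visit to the $s$-neighbourhood $A$ of $\{X_u:a'\le u<a\}$. This set is $\mathcal F_a$-measurable. Split $[a',a)$ into at most $3D/s^2$ intervals of length at most $s^2$. By Burkholder's inequality, each contributes at most $Cs^d$ to the expected size of $A$. Thus $\mathbb E[|A|\mid\mathcal F_{a'}]\le CDs^{d-2}$.

Lemma 3 and Jensen's inequality bound the left side of (4) by $CD(s^2/D)^{1/2-1/d}$. Since $d\ge3$, the claim follows.

### 3.2 The walk does not build traps

Define
$$G_T(A)=\sup_{x,\eta}\mathbb E_{x,\eta}\#\{t<T:X_t\in A\}.$$
This is at most $T$, monotone in $T$ and $A$, and subadditive in $A$.

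**Lemma 4.** *With $\beta=1/720$, we have $\mathbb E_{x,\eta}G_T(\mathcal R_T)\le CT^{1-\beta}$.*

*Proof.* Under (U), Lemma 3 gives the bound $CT^{5/6}$. So assume (T), and take $T\ge2$. Let $V$ be the span of the support of $\mu_2$, let $v=\dim V\ge1$, and set $s=\lceil T^{1/30}\rceil$.

*Step 1: sets that are sparse in each coset of $V$.* Let $n_s(A)$ be the largest size of a subset of $A$ that has diameter at most $s$ and lies in one coset of $V$. If $|A|\le T$, then
$$G_T(A)\le Cs^4T^{5/6}+CTs^{-v}n_s(A).\tag{5}$$

To see this, discard the first $s^2$ times and consider $t$ with $X_t\in A$.

Suppose $[t-s^2,t)$ contains a fresh time. At that time the walk is in the $Ls^2$-neighbourhood of $A$, which has size at most $CTs^{2d}$. By Lemma 3, the expected number of such fresh times is at most $Cs^2T^{5/6}$. Each accounts for at most $s^2$ values of $t$.

Otherwise, the last $s^2$ steps all used $\mu_2$. The probability that this happens and $X_t\in A$ is at most $\sup_y\mu_2^{*s^2}(A-y)$. Tiling $V$ by cubes of diameter $s$ and using (1) bounds this by $Cs^{-v}n_s(A)$. This proves (5).

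*Step 2: counting fresh sites in a coset.* Modulo $V$, the positions at successive fresh times follow a random walk whose step law is the image of $\mu_1$. This walk has dimension $d-v$. By (1), its expected number of visits to a point in $D$ steps is at most $Cg(D)$, where
$$g(D)=\sum_{j=1}^Dj^{-(d-v)/2}.$$
Markov's inequality and the strong Markov property give an exponential tail on the scale $Cg(D)$. Take a union bound over at most $T$ starting indices. With probability at least $1-1/T$, the following holds:

> $(*)$ Among the fresh times before $T$, any interval $[u,u+D]$ contains at most $Cg(D)\log T$ whose positions lie in a common coset of $V$.

The failure of $(*)$ contributes at most $1$ to $\mathbb E G_T(\mathcal R_T)$.

If $d-v\ge2$, take $D=T$. On $(*)$, the bound (5) gives $G_T(\mathcal R_T)\le CT^{29/30}\log^2T$, and we are done. From now on assume $d-v\le1$, so that $v\ge2$.

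*Step 3: a radial estimate.* We show that for every $\varepsilon\in(0,1)$ and every site $a$,
$$G_T(\{a\})\le C_\varepsilon T^\varepsilon.\tag{6}$$

Choose linear functionals $\phi_1,\dots,\phi_d$ that are orthonormal for $\Sigma_1+\Sigma_2$ and diagonalize $\Sigma_2$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$. Then $\lambda_2>0$. Some combination $\phi=\phi_1\cos\vartheta+\phi_3\sin\vartheta$ has $\mu_2$-variance $\lambda_2$.

The planar martingale $Z_t=(\phi,\phi_2)(X_t-a)$ has step covariance $\lambda I$, where $\lambda=1-\lambda_2$ at fresh times and $\lambda=\lambda_2$ otherwise. This is the case of Bessel dimension two in [GMW]. A projection of this kind was used for $M(3,2,2)$ in [Q].

Let $\psi(z)=(K_0+|z|^2)^\varepsilon$. Its Laplacian is at least $4\varepsilon^2(K_0+|z|^2)^{\varepsilon-1}$. The expected third-order Taylor remainder over one step is $O(\lambda(K_0+|z|^2)^{\varepsilon-3/2})$. So for large $K_0$, the process $\psi(Z_t)$ is a submartingale, with drift at least $c_\varepsilon>0$ at every non-fresh visit to $a$.

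By the strong Markov property we may start at $a$. Then $\mathbb E\psi(Z_T)\le(K_0+CT)^\varepsilon$. At most one visit to $a$ is fresh, so (6) follows.

*Step 4: conclusion.* Take $D=\lceil s^{5/2}\rceil$. Let $A'$ be the set of positions at times $t<T$ belonging to $\bigcup_{j\ge0}N(s,2^jD)$. By (4), $\mathbb E|A'|\le CTs^{-1/12}$. Applying (6) with $\varepsilon=1/720$ gives $\mathbb EG_T(A')\le CT^{1-1/720}$.

If two points of $\mathcal R_T\setminus A'$ are within distance $s$, their fresh times differ by at most $D$. So on $(*)$,
$$n_s(\mathcal R_T\setminus A')\le Cg(D)\log T.$$
In both cases $v=d-1\ge2$ and $v=d\ge3$, we have $s^{-v}g(D)\le Cs^{-1/2}$. Hence (5) gives $G_T(\mathcal R_T\setminus A')\le CT^{59/60}\log T$ on $(*)$. Subadditivity completes the proof. $\square$

Define
$$O(D)=\{t:X_t=X_u\text{ for some fresh }u\ge0\text{ with }D<t-u\le2D\}.$$
With $a$ and $a'$ as in (4), condition on $\mathcal F_a$ and then apply Lemma 4 from time $a'$ with $T=2D$. This gives
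$$\mathbb E_{x,\eta}\bigl[|O(D)\cap[a,a+D)|\ \big|\ \mathcal F_{a'}\bigr]\le CD^{1-\beta}.\tag{7}$$

### 3.3 Nullity at every scale

Let $A(\eta)$ be the set of sites whose word in $\eta$ is nonempty. For the walk started from $(x,\eta)$ and integers $s\ge1$, $K\ge4$, let $B(s,K)$ be the set of times $t\ge0$ at which $X_t$ is within distance $s$ of
$$A(\eta)\cup\{X_u:0\le u<t-Ks^2\}.$$

Call a sequence $(x_j,\eta_j,n_j)$ *light* if $n_j\to\infty$, $|A(\eta_j)|\le n_j^{5/4}$ for large $j$, and $G_{n_j}(A(\eta_j))=o(n_j)$.

**Proposition 5.** *There is a function $\delta(K)\to0$ such that, for every $s$ and $K$:*

*(i) Under $\mathbb P$, the upper density of $B(s,K)$ is almost surely at most $\delta(K)$.*

*(ii) Along any light sequence, $\limsup_j n_j^{-1}\mathbb E_{x_j,\eta_j}|B(s,K)\cap[0,n_j)|\le\delta(K)$.*

*Proof.* Put $\ell=\lfloor K^{1/12}\rfloor$ and $D_0=(K-\ell)s^2$. If $X_t\notin A(\eta)$, the first visit to $X_t$ is a fresh time. It is either more than $\ell$ steps before $t$ or not. So every $t\in B(s,K)$ satisfies one of the following:

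1. $X_t\in A(\eta)$.
2. Some fresh time in $[t-\ell,t]$ has its position within distance $s$ of $A(\eta)$.
3. $t\in\bigcup_{i\ge0}O(2^i\ell)$.
4. $[t-\ell,t]$ meets $\bigcup_{i\ge0}N(s,2^iD_0)$.

Along a light sequence, case 1 contributes $o(n_j)$ in expectation. By Lemma 3, case 2 contributes $O(\ell s\,n_j^{11/12})$.

In cases 3 and 4, only scales $D<n_j$ contribute. Summing (7) and (4) over blocks and scales proves (ii), with
$$\delta(K)=C(\ell^{-\beta}+\ell K^{-1/6}).$$

For (i), cases 1 and 2 are absent. Consider either of the remaining families of sets. At scale $D$, let $Y_i$ be the fraction of $[iD,(i+1)D)$ lying in the set. Then $Y_0=0$ and
$$\mathbb E[Y_i\mid\mathcal F_{\max(i-2,0)D}]\le a_D,$$
where $a_D$, given by (4) or (7), decays geometrically along the scales.

Let $\xi_i$ be $Y_i$ minus this conditional expectation. The $\xi_i$ are martingale differences along each residue class modulo $3$, and $\mathbb E\xi_i^2\le a_D$. Hence $\sum_{i\ge1}\xi_i/i$ converges almost surely, and the supremum of its absolute partial sums has mean at most $C\sqrt{a_D}$. Summation by parts gives
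$$\limsup_k\frac1k\sum_{i=1}^kY_i\le a_D\quad\text{a.s.},\qquad \mathbb E\sup_k\frac1k\sum_{i=1}^kY_i\le a_D+C\sqrt{a_D}.$$

For every $n$, this supremum bounds the fraction of $[0,n)$ lying in the set. The suprema are almost surely summable over the scales. By the reverse Fatou lemma, the union of the family has upper density at most $\sum_Da_D$. This proves (i). $\square$

## 4. Uniqueness of the stationary law

For a two-sided sequence $(\Delta_t)\in S^{\mathbb Z}$, define $X_0=0$, $X_{t+1}-X_t=\Delta_t$ and $\mathcal F_t=\sigma(\Delta_u:u<t)$. Call a probability measure $\nu$ on $S^{\mathbb Z}$ *admissible* if:

- **(A1)** $\nu$ is shift invariant.
- **(A2)** $\displaystyle\lim_{K\to\infty}\sup_{s\in\mathbb N}\nu(|X_u|\le s\text{ for some }u<-Ks^2)=0$.
- **(A3)** $\nu(\Delta_t=y\mid\mathcal F_t)=q(y\mid w_t)$, where $w_t$ lists all earlier departures from $X_t$.

By (A2), each site has finitely many visits before any given time, so the words in (A3) are finite. Given the past, the future is a walk with law $\mathbb P_{x,\eta}$ for the current position and configuration.

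Every shift-invariant event agrees, up to a $\nu$-null set, with an event in $\mathcal F_0$. This has two consequences. Conditioning on an invariant event of positive probability preserves admissibility. Also, almost every ergodic component of an admissible law satisfies (A3).

**Theorem 6.** *There is at most one admissible law, and any admissible law is ergodic.*

Call a time $t$ *$R$-exposed* if every $u<t$ satisfies $H_u<H_t$ or $|X_u-X_t|>R$. At such a time, all words are empty in the half-ball
$$\{z:e\cdot z\ge H_t,\ |z-X_t|\le R\}.$$

**Lemma 7.** *For each admissible $\nu$ there is $c_\nu>0$ such that, for all large integers $R$,*
$$\nu\bigl(\text{some }t\in[0,R^2]\text{ is }(R/2)\text{-exposed}\bigr)\ge c_\nu.$$

*Proof.* A fresh time exists almost surely, namely the first visit to $X_0$. So in almost every ergodic component, time $0$ is fresh with positive probability. By (P1), the covariance of $\Delta_0$ in that component is positive definite.

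Apply Birkhoff's theorem and the martingale invariance principle in each component, and use stationarity. For each fixed $K$, the process $(X_{\lfloor R^2u\rfloor}/R)_{-K\le u\le1}$ converges to a mixture $W$ of nondegenerate two-sided Brownian motions.

Let $\hat e=e/|e|$. The event
$$|W_u-3\hat e|>1\ \text{ for all }u\le0,\qquad \sup_{0\le u\le1}|W_u-4u\hat e|<\tfrac1{10}$$
has probability $c_0>0$. Indeed, given the covariance, the two halves of $W$ are independent, and Brownian motion is transient for $d\ge3$.

By (A2), choose $K$ so that, for every $R$,
$$\nu(|X_u|\le4R\text{ for some }u<-KR^2)\le c_0/2.$$
Restricted to $[-K,1]$, the Brownian event is open. So for large $R$, with probability at least $c_0/4$, both of the following hold:

- The entire past $(X_u)_{u\le0}$ avoids the closed ball of radius $R$ about $3R\hat e$.
- $|X_t-4t\hat e/R|<R/10$ for $0\le t\le R^2$.

On this event, let $\rho$ be the first $t\ge0$ with $\hat e\cdot X_t\ge3R$. Then $\rho\le R^2$ and $|X_\rho-3R\hat e|\le R/2$. Positions at times in $[0,\rho)$ are lower than $X_\rho$. Positions at negative times are at distance more than $R/2$ from it. So $\rho$ is $(R/2)$-exposed. $\square$

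We next define a family of path pieces that does not depend on $\nu$. For integers $M$ and $r$, let $\Gamma_r$ be the set of words $(y_1,\dots,y_n)$ whose partial sums $z_i$ satisfy
$$0\le e\cdot z_i<r\ \ (i<n),\qquad e\cdot z_n\ge r,\qquad \max_i|z_i|\le Mr,\qquad r^2/M\le n\le Mr^2.$$
No word in $\Gamma_r$ is a prefix of another. For $\Gamma\subset\Gamma_r$, let $\mathbb P(\Gamma)$ be the probability, under $\mathbb P$, that the steps begin with a word of $\Gamma$.

The bound $1/\log r$ below is the order of the probability that a random walk has a point of increase; see Peres [P].

**Lemma 8.** *There are $M$ and $c>0$, depending only on the rule, such that for all large $r$:*

*(i) $1/(4r)\le\mathbb P(\Gamma_r)\le b/r$.*

*(ii) Let $\Gamma\subset\Gamma_r$ satisfy $\mathbb P(\Gamma)\ge\mathbb P(\Gamma_r)/2$. Let $\nu$ be admissible and let $\rho\ge0$ be a bounded stopping time. On the event that $\rho$ is $2Mr$-exposed,*
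$$\nu\bigl(\text{a word of }\Gamma\text{ occurs as consecutive steps in }[\rho,\rho+2Mr^2)\ \big|\ \mathcal F_\rho\bigr)\ge\frac c{\log r}.$$

*Proof.* (i) Let $\tau$ be the exit time of $H$ from $[0,r)$. By (3), exit at the top has probability between $1/(2r)$ and $b/r$. Thus $\mathbb EH_\tau^2\le Cr$, and (2) gives
$$\mathbb P(\tau>Mr^2)+\mathbb P\bigl(\max_{t\le\tau}|X_t|>Mr\bigr)\le\frac C{Mr}.$$

To exit at the top before time $r^2/M$, the height must first enter $[r/2,\infty)$ before becoming negative. This has probability at most $2b/r$. It must then gain at least $r/4$ within $r^2/M$ steps, which has conditional probability at most $C/M$ by Doob's inequality. So (i) holds for every sufficiently large $M$.

(ii) All probabilities below are conditional on $\mathcal F_\rho$, on the event that $\rho$ is $2Mr$-exposed. Define the ladder times
$$\sigma_0=\rho,\qquad\sigma_{j+1}=\inf\{t>\sigma_j:H_t>H_{\sigma_j}\}.$$
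For $1\le j\le r$, put
$$U_j=\Bigl\{\sigma_j\le\rho+Mr^2,\ \max_{\rho\le t\le\sigma_j}|X_t-X_\rho|\le Mr\Bigr\}.$$

By optional stopping, $H-H_\rho$ leaves $(-br,br)$ at the top with probability at least $1/3$. In that case $\sigma_r$ has occurred by the exit time. By (2), after enlarging $M$, we have $\nu(U_j)\ge1/4$ for all $j\le r$.

On $U_j$, the time $\sigma_j$ is $Mr$-exposed. Every path in $\Gamma$, started at $X_{\sigma_j}$, stays in the empty half-ball. It therefore has exactly the same probability as under $\mathbb P$.

Let $E_j$ be the event that $U_j$ occurs and the steps from time $\sigma_j$ begin with a word of $\Gamma$. Then
$$\nu(E_j\mid\mathcal F_{\sigma_j})=\mathbf 1_{U_j}\mathbb P(\Gamma).$$
Hence $J=\sum_{j=1}^r\mathbf 1_{E_j}$ has mean at least $1/32$.

Let $i<j$. On $E_i\cap E_j$, the height after $\sigma_i$ gains at least $j-i$ before dropping below $H_{\sigma_i}$. Whether this gain occurs is decided by time $\sigma_j$, because $H_{\sigma_j}\ge H_{\sigma_i}+j-i$. By (3) and (i),
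$$\nu(E_i\cap E_j)\le\frac b{j-i}\cdot\frac br.$$
Thus $J$ has second moment at most $C\log r$. The Cauchy–Schwarz inequality gives $\nu(J>0)\ge c/\log r$. $\square$

The next proof sums these probabilities over scales, in the spirit of the cutpoint argument of James and Peres [JP].

*Proof of Theorem 6.* Fix $f:S^j\to\mathbb R$. For a word $\gamma$ of length at least $j$, let $\bar f(\gamma)$ be the average of $f$ over its subwords of $j$ consecutive letters. For large $k$, let $\theta_k$ be a median of $\bar f$ under $\mathbb P$ conditioned on $\Gamma_{2^k}$.

There is a number $\theta$ such that, for every $\varepsilon>0$,
$$\sum_{k\in\mathcal K_\varepsilon}\frac1k=\infty,\qquad\text{where }\mathcal K_\varepsilon=\{k:|\theta_k-\theta|<\varepsilon\}.\tag{8}$$
Otherwise a finite cover of $[\min f,\max f]$ would make the harmonic series converge. The choice of $\theta$ involves only $f$ and the rule.

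Let $\nu$ be admissible, and let $f^*=\lim_n\bar f(\Delta_0,\dots,\Delta_{n-1})$ be the Birkhoff limit. We claim that
$$\nu(f^*\ge\theta-\varepsilon)>0.\tag{9}$$

For large $k$, put $r=2^k$ and $R=4Mr$. Let $D_k$ be the event that $[R^2,2R^2]$ contains a $2Mr$-exposed time. Let $\rho_k$ be the first such time, or $2R^2$ if there is none. Then $D_k\in\mathcal F_{\rho_k}$. By Lemma 7 and stationarity, $\nu(D_k)\ge c_\nu$.

Let $E'_k$ be the event that some $\gamma\in\Gamma_r$ with $\bar f(\gamma)\ge\theta_k$ occurs in $[\rho_k,\rho_k+2Mr^2)$. Since $\rho_k+2Mr^2\le3R^2<\rho_{k+1}$, we have $E'_k\in\mathcal F_{\rho_{k+1}}$. Lemma 8 gives
$$\nu(E'_k\mid\mathcal F_{\rho_k})\ge\frac ck\mathbf 1_{D_k}.$$

Each partial sum of $\sum_{k\in\mathcal K_\varepsilon}\mathbf 1_{D_k}/k$, taken over large $k$, is at most the corresponding partial sum $s_n$ in (8). Its mean is at least $c_\nu s_n$. It therefore exceeds $c_\nu s_n/2$ with probability at least $c_\nu/2$. So the series diverges with probability at least $c_\nu/2$.

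By Lévy's conditional Borel–Cantelli lemma, with positive probability $E'_k$ occurs for infinitely many $k\in\mathcal K_\varepsilon$.

The word supplied by $E'_k$ has length at least $4^k/M$ and lies in $[0,48M^24^k]$. Convergence of the Birkhoff averages implies that averages over all such intervals tend to $f^*$, uniformly as $k\to\infty$. This proves (9).

If the invariant event $\{f^*<\theta-\varepsilon\}$ had positive probability, conditioning on it would give an admissible law violating (9). Hence $f^*\ge\theta$ almost surely. The same argument with the words satisfying $\bar f\le\theta_k$ gives $f^*\le\theta$.

Thus, for every $f$, the Birkhoff limit is almost surely a constant that does not depend on $\nu$. This proves uniqueness and ergodicity. $\square$

## 5. The strong law and the invariance principle

Extend the step sequence of the walk to negative times by a fixed letter. Let $\nu_n$ be the empirical measure of its shifts by $0,\dots,n-1$. This is a random probability measure on the compact space $S^{\mathbb Z}$.

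**Proposition 9.** *An admissible law $\nu_*$ exists, and $\nu_n\to\nu_*$ almost surely under $\mathbb P$. Along any light sequence, $\nu_{n_j}(f)\to\nu_*(f)$ in $L^1$ for every function $f$ of finitely many steps.*

*Proof.* First work under $\mathbb P$, and let $\nu$ be a subsequential limit of $\nu_n$. We use only countably many almost sure statements, so the argument applies to all such limits simultaneously.

Clearly $\nu$ is shift invariant. By Proposition 5(i), for each $J$ the cylinder event
$$\{|X_u|\le s\text{ for some }-J\le u<-Ks^2\}$$
has $\nu$-probability at most $\delta(K)$. Letting $J\to\infty$ gives (A2).

Let $w_t^K$ list the departures from $X_t$ during $[t-K,t)$. This is a function of the last $K$ steps, and
$$w_t^K=w_t\quad\text{whenever }t\ge K\text{ and }t\notin B(1,K).\tag{10}$$
Let $g$ be the indicator of a cylinder event of the past, and let $g_t$ be its shift by $t$. The bounded martingale differences
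$$g_t\bigl(\mathbf 1_{\{\Delta_t=y\}}-q(y\mid w_t)\bigr)$$
have averages tending to zero almost surely. By (10),
$$\bigl|\nu\bigl[g\,(\mathbf 1_{\{\Delta_0=y\}}-q(y\mid w_0^K))\bigr]\bigr|\le\delta(K).$$
By (A2), $\nu$-almost surely $w_0^K=w_0$ for all large $K$. Letting $K\to\infty$ gives (A3).

So every limit is admissible. Compactness and Theorem 6 prove the first assertion.

Along a light sequence, apply the same argument to the mean measures $\mathbb E_{x_j,\eta_j}\nu_{n_j}$. Use Proposition 5(ii) and the fact that the martingale differences have mean zero. These measures also converge to $\nu_*$.

Let $f^{(k)}$ be the average of $k$ consecutive shifts of $f$. Then $\nu_n(f)-\nu_n(f^{(k)})=O(k/n)$, so
$$\limsup_j\mathbb E_{x_j,\eta_j}|\nu_{n_j}(f)-\nu_*(f)|\le\nu_*\bigl(|f^{(k)}-\nu_*(f)|\bigr).$$
The right side tends to zero as $k\to\infty$, by ergodicity. $\square$

*Proof of Theorem 1(a),(b).* Define
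$$p=\nu_*(w_0=\varnothing),\qquad\Sigma=\nu_*(\Delta_0\Delta_0^\top).$$
As in Lemma 7, $p>0$ and $\Sigma$ is positive definite. Property (P3) gives $p<1$. In case (T), (A3) gives $\Sigma=p\Sigma_1+(1-p)\Sigma_2$.

Apply Proposition 9 to $\mathbf 1_{\{w_0^K=\varnothing\}}$, use (10) and Proposition 5(i), and let $K\to\infty$. This proves $|\mathcal R_n|/n\to p$. Applying Proposition 9 to $\Delta_0\Delta_0^\top$ proves the rest of (a). Part (b) follows from the martingale invariance principle. $\square$

## 6. The radial process and transience

Put $\|x\|=|\Sigma^{-1/2}x|$, $L'=\max_{y\in S}\|y\|$ and $\alpha=\beta/8$. Call a set $A$ *$T$-thin* if $|A|\le T$ and $G_T(A)\le T^{1-\beta/2}$. Subsets of $T$-thin sets are $T$-thin. By Lemma 4,
$$\mathbb P(\mathcal R_T\text{ is not }T\text{-thin})\le CT^{-\beta/2}.\tag{11}$$

**Lemma 10.** *Let $T$ be sufficiently large. Suppose that $A(\eta)$ is $T$-thin and*
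$$T^{1/2-\alpha}\le R\le T^{1/2}/\log T,\qquad\bigl|\|x\|-R\bigr|\le L'.$$
*Then, with $\mathbb P_{x,\eta}$-probability at least $3/5$, $\|X\|$ enters $[2R,\infty)$ before $[0,R/2]$.*

*Proof.* Suppose there are counterexamples $(T_j,R_j,x_j,\eta_j)$ with $T_j\to\infty$. Passing to a subsequence, assume that $x_j/R_j$ converges.

Fix $u>0$ and put $n_j=\lfloor uR_j^2\rfloor$. For large $j$ we have $n_j\le T_j\le n_j^{5/4}$, and also $T_j^{1-\beta/2}=o(n_j)$. So $(x_j,\eta_j,n_j)$ is light.

By Proposition 9 and the martingale invariance principle, $\|X_{\lfloor uR_j^2\rfloor}\|/R_j$ converges to a $d$-dimensional Bessel process started at $1$. The exit probabilities therefore converge to the probability that this process hits $2$ before $1/2$. That probability is $1/(1+2^{2-d})\ge2/3$, a contradiction. $\square$

*Proof of Theorem 1(c).* The upper bound follows from Azuma's inequality. For the lower bound, fix $0<\varepsilon\le\alpha/3$. For large $N$, put
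$$T=\lceil N^{1+\varepsilon}\rceil,\qquad r_i=2^iN^{1/2-2\varepsilon},\qquad i_0=\lfloor\varepsilon\log_2N\rfloor.$$
Let $i_1$ be the largest index with $r_{i_1}\le T^{1/2}/\log T$. Then $r_0\ge T^{1/2-\alpha}$ and $0<i_0<i_1$.

Let $\tau_0$ be the first time that $\|X\|\ge r_{i_0}$, and set $I_0=i_0$. Given $\tau_j$ and $I_j$, let $\tau_{j+1}$ be the next time that $\|X\|\ge r_{I_j+1}$ or $\|X\|\le r_{I_j-1}$. Set $I_{j+1}=I_j+1$ or $I_j-1$ accordingly. Stop when $I_j\in\{0,i_1\}$ or when $\mathcal R_{\tau_j}$ is not $T$-thin.

By Lemma 10, the stopped process $(2/3)^{I_j}$ is a supermartingale.

If $\|X_n\|\le r_0$ for some $n\in[N,2N]$, then one of the following occurs:

- $\tau_0>N$. By (2), this has probability at most $CN^{-2\varepsilon}$.
- $\mathcal R_T$ is not $T$-thin. This is bounded by (11).
- $\max_{n\le2N}\|X_n\|\ge r_{i_1}$. By Doob's inequality, this has probability at most $CN^{-\varepsilon}\log^2N$.
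- The stopped process $I$ reaches $0$. This has probability at most $(2/3)^{i_0}$.

All four bounds are summable over $N=2^k$. By Borel–Cantelli, almost surely $\|X_n\|\ge(n/2)^{1/2-2\varepsilon}$ for all large $n$. Let $\varepsilon\downarrow0$ along a sequence. $\square$

## 7. Proof of Corollary 2

Let $\lambda$ be the law of the rule at one site. Define posterior laws by $\lambda_\varnothing=\lambda$ and
$$\lambda_{wy}(dq)\propto q(y\mid w)\,\lambda_w(dq),$$
taking $\lambda_{wy}=\lambda_w$ if the normalizing constant vanishes. Put $\bar q(y\mid w)=\int q(y\mid w)\,\lambda_w(dq)$.

The walk with rule $\bar q$ started from $(x,\eta)$ is a mixture of quenched walks, in which the rules at the sites $z$ are sampled independently from $\lambda_{\eta(z)}$. Hence $\bar q$ satisfies (U). Started from empty words, this walk has the annealed law.

Theorem 1 applies to $\bar q$. By Fubini's theorem, its almost sure conclusions (a) and (c) hold in almost every environment. In each such environment the walk is a martingale with bounded increments, so (a) and the martingale invariance principle give (b). $\square$
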